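\documentclass[11pt]{amsart}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}
\usepackage{amssymb,latexsym}
\usepackage[headings]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{THM}{Main Theorem}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand\s{\subseteq}
\newcommand\sq{\sqsubseteq}
\newcommand\br{\blacktriangleright}
\newcommand\res{\mathbin\upharpoonright}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\fA{\mathfrak A}
\newcommand\nlhd{\ntriangleleft}
\newcommand\ain{\mathsf{in}}
\newcommand\aout{\mathsf{out}}
\newcommand\ban{\mathsf{ban}}
\newcommand\alink{\mathsf{link}}
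\newcommand\tape{\mathsf{tape}}
\newcommand\acol{\mathsf{col}}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\reg}{Reg}
\DeclareMathOperator{\tr}{Tr}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\ch{\textup{CH}}

\subjclass[2020]{Primary 03E35; Secondary 03E05, 03E45, 03E55}

\begin{document}
\begin{abstract}
Jensen showed that $\gch$ is compatible with Souslin's hypothesis. The same problem for $\aleph_2$ goes back to the 1970s, and a weakly compact cardinal has been the expected price of a solution.

In this paper, we compute the exact consistency strength of $\gch$ together with the nonexistence of $\aleph_2$-Souslin trees. It is that of a cardinal $\kappa$ which is second-order indescribable at every transfinite level below $\kappa^+$. Thus a large cardinal compatible with $V=L$ suffices, and a weakly compact cardinal does not.
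\end{abstract}

\title{The consistency strength of GCH with no $\aleph_2$-Souslin trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
An \emph{$\aleph_2$-Souslin tree} is a tree of height $\omega_2$ with no chains and no antichains of size $\aleph_2$.
Jensen proved that $\gch$ does not entail an $\aleph_1$-Souslin tree \cite{DJ}. Whether it entails an $\aleph_2$-Souslin tree was asked in \cite{KM}. The following theorem shows that a negative answer requires large cardinals.

\begin{thm}[Gregory, \cite{Gr}]\label{gregory}
Suppose that $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. Then $\diamondsuit(E^{\omega_2}_\omega)$ holds. If, in addition, $E^{\omega_2}_\omega$ has a non-reflecting stationary subset, then there exists an $\aleph_2$-Souslin tree.
\end{thm}

From a weakly compact cardinal, Laver and Shelah \cite{LS} obtained a model of $\ch$ with no $\aleph_2$-Souslin trees, but there $2^{\aleph_1}>\aleph_2$. Under $\gch$, such trees are hard to avoid. Brodsky and Rinot \cite{BR} found a wide class of notions of forcing that add one, and showed that the L\'evy collapse of an inaccessible cardinal does so as well. Rinot \cite{Ri1,Ri2} proved that if $\gch$ holds and there are no $\aleph_2$-Souslin trees, then $\aleph_2$ is weakly compact in $L$. Asper\'o and Golshani \cite{AG} announced that, conversely, any weakly compact cardinal can be made the $\aleph_2$ of such a model.

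Here we determine the consistency strength, and it turns out to be higher.

\begin{defn}\label{maindef}
For an inaccessible cardinal $\theta$, define by recursion on $\nu<\theta^+$:
$$\fA^\theta_\nu:=(H_{\theta^+},\in,\tr^\theta_\nu),\quad\text{where }\tr^\theta_\nu:=\{(\mu,\varphi,x)\mid \mu<\nu\ \&\ \fA^\theta_\mu\models\varphi(x)\}.$$
A model $N\prec\fA^\theta_\nu$ is \emph{correct} if $\delta:=N\cap\theta$ is an inaccessible cardinal below $\theta$, $|N|=\delta$, and the transitive collapse is an elementary embedding of $N$ into $\fA^\delta_{\otp(N\cap\nu)}$.

An inaccessible cardinal $\kappa$ is \emph{transfinitely indescribable} if for every $\nu<\kappa^+$, every element of $H_{\kappa^+}$ belongs to a correct $N\prec\fA^\kappa_\nu$.
\end{defn}

The case $\nu=0$ corresponds to $\Pi^1_n$-indescribability for all $n$ at once. The whole definition is a version, phrased with truth predicates, of ``$\Pi^1_\xi$-indescribable for every $\xi<\kappa^+$'', as studied by Sharpe and Welch \cite{SW} and by Cody \cite{Co}. We shall work with Definition~\ref{maindef} only.

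\begin{THM} The following are equiconsistent over $\zfc$:
\begin{enumerate}
\item $\gch$ holds, and there are no $\aleph_2$-Souslin trees;
\item there exists a transfinitely indescribable cardinal.
\end{enumerate}
\end{THM}

The two directions read as follows.

\begin{THMA} Suppose that $\kappa$ is transfinitely indescribable and $\gch$ holds. Then some $\sigma$-closed, $\kappa^+$-cc notion of forcing of size $\kappa^+$ forces that $\kappa=\aleph_2$, that $\gch$ holds, and that there are no $\aleph_2$-Souslin trees.
\end{THMA}

\begin{THMB} Suppose that $2^{\aleph_0}=\aleph_1$, $2^{\aleph_1}=\aleph_2$, and there are no $\aleph_2$-Souslin trees. Then $\aleph_2$ is transfinitely indescribable in $L$.
\end{THMB}

We shall see that transfinite indescribability passes to $L$, so assuming $\gch$ in Theorem~A costs nothing. Every $\Pi^2_1$-indescribable cardinal is transfinitely indescribable, and every transfinitely indescribable cardinal is a limit of weakly compact cardinals. In particular, Theorem~B rules out the conclusion announced in \cite{AG} for the least weakly compact cardinal of $L$. No result of that preprint is used here.

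For Theorem~B, we use a Souslin-tree construction from \cite{BR} to obtain clubs in $\omega_2$ whose initial segments are fast over inner models. We then climb the hierarchy by a least-counterexample argument in the tradition of Magidor \cite{Ma} and Jech and Shelah \cite{JS}. Recently, Fernandes \cite{Fe} showed that a regular uncountable cardinal with no amenable $C$-sequence is equiconsistent with a cardinal $\kappa$ that is $\Pi^1_\xi$-indescribable for all $\xi<\kappa^+$. His induction also carries along a reflection statement at smaller cardinals, and it is the closest precedent for the second half of our argument.

For Theorem~A, we first collapse $\kappa$ to $\aleph_2$, and then add $\kappa^+$ many antichains without adding $\omega_1$-sequences. The difficulty is to secure this last point at limit stages. Our solution is to let a condition declare that an initial part of the generic object is a copy of an object that was already added by the collapse. Copying was proposed as a means of controlling cardinal arithmetic in \cite{AM} and \cite{AG}. Here the copies are made only at heights of countable cofinality, where the trees impose no requirement. We also borrow the promises of Jensen and Shelah \cite{DJ}, \cite[Ch.~V]{Sh}, the splitting argument of \cite{LS}, and Mitchell's use of side conditions to obtain reductions \cite{Mi}.

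\subsection*{Notation}
\emph{Inaccessible} means strongly inaccessible. Write $E^\kappa_\lambda:=\{\alpha<\kappa\mid\cf(\alpha)=\lambda\}$. For a set of ordinals $C$, let $\acc^+(C)$ be the set of its nonzero limit points below $\sup(C)$, $\acc(C)$ the set of its nonzero limit points that belong to $C$, and $\nacc(C):=C\setminus\acc(C)$. Write $D\sq^*C$ if $D$ and $C\cap\sup(D)$ agree above some ordinal less than $\sup(D)$. Forcing conditions will be ordered by reverse inclusion.

\section{Indescribability}

For an inaccessible $\theta$ and $\nu<\theta^+$, let $I^\theta_\nu$ consist of all $X\s\theta$ for which there is $x\in H_{\theta^+}$ such that no correct $N\prec\fA^\theta_\nu$ with $x\in N$ satisfies $N\cap\theta\in X$. This is a normal ideal containing the nonstationary sets, and it may be improper. For $\mu<\nu$, we have $I^\theta_\mu\s I^\theta_\nu$, and $I^\theta_\mu$ is uniformly definable in $\fA^\theta_\nu$ from $\mu$. Evidently, $\kappa$ is transfinitely indescribable iff every $I^\kappa_\nu$ is proper.

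A \emph{$\theta$-filtration} is a continuous $\in$-chain $\vec M=\langle M_\alpha\mid\alpha<\theta\rangle$ of elementary submodels of a large $H_\chi$, with $\theta\in M_0$, $|M_\alpha|<\theta$ and $M_\alpha\cap\theta\in\theta$. Put
$$M_\theta:=\bigcup_{\alpha<\theta}M_\alpha\quad\text{and}\quad C(\vec M):=\{\alpha\in\acc(\theta)\mid M_\alpha\cap\theta=\alpha\}.$$
Note that $\mathcal P(M_\alpha)\s M_{\alpha+1}$. For $\alpha\in C(\vec M)$, we have $|M_\alpha|=\alpha$, $M_\alpha\cap V_\theta=V_\alpha$, and ${}^{<\cf(\alpha)}M_\alpha\s M_\alpha$.

\begin{lemma}\label{filtration}
Suppose that $\vec M$ is a $\theta$-filtration and $\nu\in M_\theta\cap\theta^+$. Then for $I^\theta_\nu$-almost all $\delta$, we have that $\delta\in C(\vec M)$ and $M_\delta\cap H_{\theta^+}$ is a correct submodel of $\fA^\theta_\nu$.
\end{lemma}
\begin{proof}
Write $N_\alpha:=M_\alpha\cap H_{\theta^+}$. Suppose that $N\prec\fA^\theta_\nu$ is correct and contains $\langle N_\alpha\mid\alpha<\theta\rangle$, and put $\delta:=N\cap\theta$. Then $N_\delta=N\cap N_\theta$ and $\nu\in N_\delta$. So $N_\delta\prec\fA^\theta_\nu$, and hence $N_\delta\prec N$. As $N_\theta$ is transitive, the collapse of $N$ extends that of $N_\delta$.
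\end{proof}

\begin{prop}\label{basic}
Every $\Pi^2_1$-indescribable cardinal is transfinitely indescribable. A transfinitely indescribable cardinal is a limit of weakly compact cardinals, and is transfinitely indescribable in $L$.
\end{prop}
\begin{proof}
Given $\nu$ and $x$, code a transitive $M\prec\fA^\kappa_\nu$ of size $\kappa$ with $x\in M$ by a subset of $V_\kappa$. The assertion that this set codes a transitive elementary submodel of some $\fA^\kappa_\mu$ is $\Pi^2_1$, since $\mu$ can be read from the code and the truth predicates form a uniquely determined third-order object. Reflecting it to an inaccessible in a suitable club gives a correct model containing $x$.

Next, let $\kappa$ be transfinitely indescribable. Correct submodels of $\fA^\kappa_0$ reflect all second-order statements. So $\kappa$ is weakly compact, and this fact reflects too.

Finally, $(\fA^\theta_\nu)^L$ is uniformly definable in $\fA^\theta_\nu$ whenever $\nu<(\theta^+)^L$. Indeed, the recursion theorem gives a translation of formulas that relativizes the quantifiers to $L$ and applies the same translation inside the truth predicate. Now take a $\kappa$-filtration $\vec M$ of $L$ with given $\nu,x\in M_0\cap (H_{\kappa^+})^L$, and put $N_\alpha:=M_\alpha\cap(H_{\kappa^+})^L$. If $N\prec\fA^\kappa_\nu$ is correct and contains $\langle N_\alpha\mid\alpha<\kappa\rangle$, then, as in Lemma~\ref{filtration}, $N_{N\cap\kappa}$ is correct in $L$.
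\end{proof}

\section{A Souslin tree from a failure of indescribability}

This section is devoted to Theorem~B. Throughout, $\kappa:=\aleph_2$, and we assume that $2^{\aleph_0}=\aleph_1$, that $2^{\aleph_1}=\aleph_2$, and that there are no $\kappa$-Souslin trees. Besides Theorem~\ref{gregory}, we need two known results. The first is a special case of the construction from $\boxtimes^*(E^\kappa_{\ge\omega_1})$.

\begin{fact}[{\cite[\S2]{BR}}]\label{brfact}
Assume $\ch+\diamondsuit(\kappa)$. Suppose that $C_\delta$ is a club in $\delta$ for each $\delta\in E^\kappa_{\omega_1}$, and:
\begin{itemize}
\item $C_\alpha\sq^*C_\delta$ whenever $\alpha\in\acc(C_\delta)\cap E^\kappa_{\omega_1}$;
\item for every cofinal $A\s\kappa$, stationarily many $\delta$ satisfy $\sup(\nacc(C_\delta)\cap A)=\delta$.
\end{itemize}
Then there exists a $\kappa$-Souslin tree.
\end{fact}

\begin{fact}[Jensen, {\cite[\S5]{Je}}; see also {\cite[Ch.~IV]{De}}]\label{jensen}
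If there is $A\s\kappa$ such that every $\alpha<\kappa$ has size at most $\omega_1^V$ in $L[A\cap\alpha]$, then $\square_{\omega_1}$ holds. In particular, $E^\kappa_\omega$ then has a non-reflecting stationary subset.
\end{fact}

\begin{lemma}\label{regular}
For every $B\s\kappa$, stationarily many $\alpha<\kappa$ are regular in $L[B\cap\alpha]$. Also, $|\mathcal P(\alpha)\cap L[B\cap\alpha]|\le\aleph_1$ for all $\alpha<\kappa$.
\end{lemma}
\begin{proof}
Suppose that $K$ is a club of multiples of $\omega_1$ such that every $\alpha\in K$ is singular in $L[B\cap\alpha]$. Let $A$ code $B$ on the even ordinals. For $\alpha\in K\cup\{0\}$, let $A$ code, on the odd ordinals of $[\alpha,\alpha+\omega_1)$, a well-ordering of $\omega_1$ of type $\min(K\setminus(\alpha+1))$. A least $\beta$ of size greater than $\omega_1^V$ in $L[A\cap\beta]$ would be regular there, and would be a limit point of $K$. So there is no such $\beta$, contradicting Fact~\ref{jensen} and Theorem~\ref{gregory}.

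Applied to $B\cap\alpha$, this shows that $\kappa$ is a limit cardinal of $L[B\cap\alpha]$. That model satisfies $\gch$ above $\alpha$, so the second assertion follows.
\end{proof}

The next lemma is where Souslin trees enter. Kojman and Shelah \cite{KS} used one non-reflecting stationary set to obtain guessing at points of cofinality $\omega_1$. Here we handle many non-reflecting sets at once.

\begin{lemma}\label{avoid}
Suppose that $\mathcal Z\s\mathcal P(E^\kappa_\omega)$, and that for every $\delta\in E^\kappa_{\omega_1}$, the family $\{Z\cap\delta\mid Z\in\mathcal Z\}$ consists of at most $\aleph_1$ many sets, all nonstationary in $\delta$. Then there is a cofinal $X\s E^\kappa_\omega$ such that $X\cap Z$ is countable for every $Z\in\mathcal Z$.
\end{lemma}
\begin{proof}
By $\ch$, we may assume that $\mathcal Z$ is nonempty and closed under countable unions. For $\alpha\in E^\kappa_{\omega_1}$, fix a $\s$-increasing sequence $\langle Z_{\alpha,j}\mid j<\omega_1\rangle$ in $\mathcal Z$ such that for each $Z\in\mathcal Z$, some $Z_{\alpha,j}$ covers $Z\cap\alpha$. For every nonzero limit $\alpha<\kappa$, fix an increasing, continuous and cofinal $c_\alpha:\cf(\alpha)\to\alpha$. When $\cf(\alpha)=\omega_1$, a diagonal intersection allows us to demand that $c_\alpha(j)\notin Z_{\alpha,i}$ for all $i<j$.

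By recursion on $\alpha$, we define closed sets $D^n(\alpha,Z)$ with maximum $\alpha$, for $n<\omega$ and $Z\in\mathcal Z$:

$\br$ Let $D^n(0,Z):=\{0\}$ and $D^n(\alpha+1,Z):=D^n(\alpha,Z)\cup\{\alpha+1\}$.

$\br$ If $\cf(\alpha)=\omega$, let $D^n(\alpha,Z):=\{\alpha\}\cup\bigcup_{k\le n}D^n(c_\alpha(k),Z)$.

$\br$ If $\cf(\alpha)=\omega_1$, first define a club in $\alpha$ that does not depend on $Z$:
$$C^n_\alpha:=c_\alpha[\omega_1]\cup\bigcup_{j<\omega_1}\bigl(D^n(c_\alpha(j+1),Z_{\alpha,j})\setminus c_\alpha(j)\bigr).$$
Then, for the least $j$ with $Z\cap\alpha\s Z_{\alpha,j}$, let $D^n(\alpha,Z):=D^n(c_\alpha(j),Z)\cup(C^n_\alpha\setminus c_\alpha(j))\cup\{\alpha\}$.

Each case preserves the following properties:
\begin{itemize}
\item $\langle D^n(\alpha,Z)\mid n<\omega\rangle$ is $\s$-increasing, with union $\alpha+1$;
\item $\acc(D^n(\alpha,Z))\cap Z=\emptyset$;
\item $C^n_\delta\sq^*D^n(\alpha,Z)$ for all $\delta\in\acc(D^n(\alpha,Z))\cap E^\kappa_{\omega_1}$.
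\end{itemize}
So, for each $n$, the clubs $C^n_\delta$ satisfy the first bullet of Fact~\ref{brfact}. Moreover, for all $Z\in\mathcal Z$ and $\delta\in E^\kappa_{\omega_1}$, all sufficiently large elements of $Z\cap\delta$ belong to $\bigcup_n\nacc(C^n_\delta)$.

By $\diamondsuit(E^\kappa_\omega)$, fix sets $A_{\beta,n}\s\beta$ that guess $\omega$-sequences of subsets of $\kappa$ at stationarily many $\beta\in E^\kappa_\omega$. As in \cite{BR}, obtain $\hat C^n_\delta$ from $C^n_\delta$ by replacing each non-minimal $\beta\in\nacc(C^n_\delta)$ with the least element of $A_{\beta,n}\cup\{\beta\}$ above $\sup(C^n_\delta\cap\beta)$. This preserves the first bullet of Fact~\ref{brfact}, so the second must fail. Thus, for each $n$, there are a cofinal $A_n\s\kappa$ and a club $K_n$ such that $\sup(\nacc(\hat C^n_\delta)\cap A_n)<\delta$ for all $\delta\in K_n\cap E^\kappa_{\omega_1}$. Consider the stationary set
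$$X:=\Bigl\{\beta\in E^\kappa_\omega\cap\bigcap\nolimits_nK_n\Bigm| \text{for all $n$, }A_{\beta,n}=A_n\cap\beta\text{ is cofinal in }\beta\Bigr\}.$$
If $X\cap Z$ is uncountable, then it is cofinal in some $\delta\in E^\kappa_{\omega_1}\cap\bigcap_nK_n$. As $\cf(\delta)>\omega$, $X\cap\nacc(C^n_\delta)$ is cofinal in $\delta$ for some $n$. But then so is $\nacc(\hat C^n_\delta)\cap A_n$, which is a contradiction.
\end{proof}

By Lemma~\ref{regular}, the limit cardinals of $L$ in the interval $(\omega_1,\kappa)$ form a club $\Lambda$. Its elements are closed under G\"odel pairing, which we use for all coding.

\begin{defn}
Let $B\s\kappa$, and let $\theta$ be either $\kappa$ or an element of $\acc(\Lambda)\cap E^\kappa_{\omega_1}$. A club $C$ in $\theta$ is \emph{$B$-local} if $C\s\Lambda$ and $C\cap\alpha\in L[B\cap\alpha]$ for all $\alpha\in\acc(C)\cup\{\theta\}$.

Let $\reg(B)$ be the set of $\theta\in\acc(\Lambda)\cap E^\kappa_{\omega_1}$ in which every $B$-local club has order-type $\theta$. Let $\mathcal F$ consist of all subsets of $\kappa$ that include $K\cap\reg(B)$ for some club $K$ and some $B\s\kappa$.
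\end{defn}

Every element of $\reg(B)$ is inaccessible in $L$.

\begin{lemma}
$\mathcal F$ is a proper normal filter.
\end{lemma}
\begin{proof}
If $B$ codes $\langle B_i\mid i<\kappa\rangle$, then for $i<\theta$, every $B_i$-local club in $\theta$ has a $B$-local tail. This gives closure under intersections and diagonal intersections.

Suppose that a club $K\s\acc(\Lambda)$ is disjoint from $\reg(B)$. The set $S$ of all $\alpha\in K$ that are regular in $L[B\cap\alpha]$ is stationary. Every $\theta\in K\cap E^\kappa_{\omega_1}$ has a $B$-local club $C$ with $\otp(C)<\theta$, and then $S$ contains neither $\theta$ nor any element of $\acc(C)$ above $\otp(C)$. So $S$ is a non-reflecting subset of $E^\kappa_\omega$, contradicting Theorem~\ref{gregory}.
\end{proof}

\begin{lemma}\label{fast}
For every $B\s\kappa$, there is $R\in\mathcal F$ such that for all $\theta\in R\cup\{\kappa\}$:
\begin{enumerate}
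\item every $B$-local club in $\theta$, and hence every club in $\theta$ from $L$, contains all sufficiently large elements of $R\cap\theta$;
\item if $\langle U_i\mid i<\theta\rangle$ is a sequence of bounded subsets of $\theta$, and $\langle U_i\cap\alpha\mid i<\alpha\rangle\in L[B\cap\alpha]$ for all $\alpha\in(\Lambda\cap\theta)\cup\{\theta\}$, then $\alpha\notin\bigcup_{i<\alpha}U_i$ for all sufficiently large $\alpha\in R\cap\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first record the amount of regularity that is available.
\begin{claim}\label{bounding}
Let $B'\s\kappa$ and $\theta\in\reg(B')\cup\{\kappa\}$, and let $C$ be a $B'$-local club in $\theta$. Suppose that each $U_i$ is bounded in $\theta$, and that $\langle U_i\cap\alpha\mid i<\alpha\rangle\in L[B'\cap\alpha]$ for all $\alpha\in\acc(C)\cup\{\theta\}$. Then $g(j):=\sup\bigcup_{i<j}U_i$ is below $\theta$ for all $j<\theta$.
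\end{claim}
\begin{proof}
This is clear for $\theta=\kappa$. Otherwise, let $j$ be a least counterexample. Then $g[j]$ is a club in $\theta$. For $\alpha\in\acc(C)\cup\{\theta\}$ above $j$, the part of $g\res j$ with values below $\alpha$ can be computed in $L[B'\cap\alpha]$. So $(C\cap g[j])\setminus(j+1)$ is a $B'$-local club of order-type at most $j$, which is impossible.
\end{proof}

Fix surjections $f_\gamma:\omega_1\to\gamma$ for $0<\gamma<\kappa$. For a $B$-local club $C$, in any $\theta$, and $i<\omega_1$, let
$$Z_i(C):=\{f_\gamma(i)\mid\gamma\in\nacc(C),\ f_\gamma(i)>\sup(C\cap\gamma)\}\cap E^\kappa_\omega.$$
This set is disjoint from $C$ and has at most one point in each gap of $C$, so it reflects nowhere. Its intersection with $\delta<\kappa$ is determined by $i$, $C\cap\delta$, and at most one further ordinal below $\delta$. As $C\cap\delta\in L[B\cap\delta]$, Lemma~\ref{regular} shows that Lemma~\ref{avoid} applies to the family of all these sets. Let $X$ be the outcome. Let $B'$ code $B$, $X$ and $\langle f_\gamma\mid 0<\gamma<\kappa\rangle$, and put $R:=\acc^+(X)\cap\reg(B')$.

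(1) Given $C$, apply Claim~\ref{bounding} to $U_i:=X\cap Z_i(C)$ for $i<\omega_1$, the other $U_i$ being empty. Their union is $(X\cap\theta)\setminus C$, so this set is bounded in $\theta$. As $C$ is closed, we are done.

(2) By Claim~\ref{bounding}, applied with $\Lambda\cap\theta$, the set $\{\alpha\in\Lambda\cap\theta\mid g[\alpha]\s\alpha\}$ is a club in $\theta$. It is $B$-local, so Clause~(1) applies to it.
\end{proof}

\begin{thm}\label{lower} $\kappa$ is transfinitely indescribable in $L$.
\end{thm}
\begin{proof}
All structures $\fA^\theta_\nu$ in this proof are computed in $L$. Given $\xi<(\kappa^+)^L$ and $x\in (H_{\kappa^+})^L$, fix in $L$ a $\kappa$-filtration $\vec M$ with $\xi,x\in M_0$. For $\nu\le\xi$ and $\alpha\le\kappa$, write $\nu_\alpha:=\otp(M_\alpha\cap\nu)$. When dealing with $\nu$, we consider only $\kappa$ and those $\alpha\in C(\vec M)\cap\reg(\emptyset)$ for which $\nu\in M_\alpha$.

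For a set of ordinals $a\in L$, let $\lfloor a\rfloor$ be the set that it codes via pairing and the Mostowski collapse, or $\emptyset$ if it is not a code. Write $\alpha\models_\nu\varphi(\vec a)$ for
$$\fA^\alpha_{\nu_\alpha}\models\varphi(\lfloor a_1\cap\alpha\rfloor,\dots,\lfloor a_k\cap\alpha\rfloor).$$
We prove the following by lexicographic induction on $(\nu,n)\in(\xi+1)\times\omega$.
\begin{itemize}
\item[$(*)_{\nu,n}$] There is $R_{\nu,n}\in\mathcal F$ such that for every $\theta\in R_{\nu,n}\cup\{\kappa\}$, every prenex $\varphi$ with $n$ quantifiers, and all $\vec a$ from $\mathcal P(\theta)\cap L$, all sufficiently large $\alpha\in R_{\nu,n}\cap\theta$ satisfy: $\alpha\models_\nu\varphi(\vec a)$ iff $\theta\models_\nu\varphi(\vec a)$.
\end{itemize}
Both this property and the conclusion of Lemma~\ref{fast} persist when the set is shrunk.

$\br$ Suppose that $n=0$. Take $R$ from Lemma~\ref{fast} with $B:=\emptyset$, and let
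$$R_{\nu,0}:=\{\theta\in R\mid \theta\in R_{\mu,m}\text{ for all }\mu\in M_\theta\cap\nu\text{ and }m<\omega\}.$$
It suffices to treat atomic formulas. Given $\theta$, take in $L$ a $\theta$-filtration containing the relevant objects. For club many $\alpha$, the collapse of its $\alpha^{\text{th}}$ model sends $\lfloor a\rfloor$ to $\lfloor a\cap\alpha\rfloor$ and any prescribed $\mu_\theta$ to $\mu_\alpha$. By Lemma~\ref{fast}(1), this takes care of $\in$ and $=$. It also takes care of $\tr(\lfloor a\rfloor)$, unless $\lfloor a\rfloor=(\mu_\theta,\psi,\lfloor a'\rfloor)$ with $\mu\in M_\theta\cap\nu$. In that case, $\lfloor a\cap\alpha\rfloor=(\mu_\alpha,\psi,\lfloor a'\cap\alpha\rfloor)$ for all large $\alpha\in R\cap\theta$, and we apply $(*)_{\mu,m}$ to a prenex form of $\psi$.

$\br$ Suppose that $R_0$ witnesses $(*)_{\nu,n}$. For $k=0,1$, let $R_{k+1}\s R_k$ be given by Lemma~\ref{fast} with $B:=R_k$. We show that $R_2$ witnesses $(*)_{\nu,n+1}$. It suffices to treat $\varphi=\exists y\,\psi$. If $\theta\models_\nu\varphi(\vec a)$, then we apply $(*)_{\nu,n}$ to a witness. So assume that $\theta\in R_2\cup\{\kappa\}$ and $\theta\not\models_\nu\varphi(\vec a)$, and put $F:=\{\alpha\in R_1\cap\theta\mid\alpha\models_\nu\varphi(\vec a)\}$.

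For $\alpha\in F$, let $y^\alpha$ be the $<_L$-least subset of $\alpha$ with $\alpha\models_\nu\psi(y^\alpha,\vec a)$. Let $J^\alpha$ be the least level of $L$ that contains $\alpha$ and $y^\alpha$ and models $\mathsf{ZF}^-$. Let $K^\alpha$ be the set of all $\beta<\alpha$ such that the Skolem hull of $\beta\cup\{\alpha,y^\alpha\}$ in $J^\alpha$ meets $\alpha$ in $\beta$. This is a club in $\alpha$, and it belongs to $L$.

\begin{claim}\label{least} Let $\alpha\in F$. Then all sufficiently large $\beta\in R_1\cap\alpha$ satisfy $\beta\in F\cap K^\alpha$ and $y^\beta=y^\alpha\cap\beta$.
\end{claim}
\begin{proof}
By $(*)_{\nu,n}$ and Lemma~\ref{fast}(1), all large $\beta\in R_1\cap\alpha$ lie in $K^\alpha$ and satisfy $\beta\models_\nu\psi(y^\alpha,\vec a)$. It remains to verify minimality, and for this we may assume that $y^\alpha\neq\emptyset$. In $L$, list the subsets of $\alpha$ that precede $y^\alpha$ as $\langle y_i\mid i<\alpha\rangle$. By condensation, $\langle y_i\cap\beta\mid i<\beta\rangle$ lists the subsets of $\beta$ that precede $y^\alpha\cap\beta$, for all $\beta$ in some club from $L$. By $(*)_{\nu,n}$, each of the sets $\{\beta\in R_0\cap\alpha\mid\beta\models_\nu\psi(y_i,\vec a)\}$ is bounded in $\alpha$. Now apply both clauses of Lemma~\ref{fast}.
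\end{proof}

For $i<\theta$, let $U_i$ be the set of all $\alpha\in F$ above $i$ for which the conclusion of Claim~\ref{least} holds at every $\beta\in R_1\cap(i,\alpha)$.

\begin{claim} Each $U_i$ is bounded in $\theta$.
\end{claim}
\begin{proof}
Suppose not. For $\beta<\alpha$ in $U_i$, condensation gives an elementary embedding of $J^\beta$ into $J^\alpha$ that fixes $\beta$ pointwise and sends $(\beta,y^\beta)$ to $(\alpha,y^\alpha)$. As $J^\beta$ is the hull of $\beta\cup\{\beta,y^\beta\}$, these embeddings are unique, and so they commute. Since $\cf(\theta)>\omega$, their direct limit is well-founded, and hence is isomorphic to a level of $L$. The common image of the $y^\alpha$ is $y:=\bigcup_{\alpha\in U_i}y^\alpha$, so $y\in L$. By $(*)_{\nu,n}$, we get $\theta\models_\nu\psi(y,\vec a)$, contrary to our assumption.
\end{proof}

For every $\alpha\le\theta$, the sequence $\langle U_i\cap\alpha\mid i<\alpha\rangle$ belongs to $L[R_1\cap\alpha]$. Every $\alpha\in F$ lies in $\bigcup_{i<\alpha}U_i$. So, by Lemma~\ref{fast}(2), $F\cap R_2$ is bounded in $\theta$. This completes the induction.

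Finally, pick $\alpha\in\bigcap_nR_{\xi,n}$ which is sufficiently large, in the sense of $(*)_{\xi,n}$ with $\theta=\kappa$, for all $n$, all $\varphi$ and all $\vec a$ from $M_\alpha$. This is possible since $\mathcal F$ extends the club filter. Then, in $L$, $M_\alpha\cap H_{\kappa^+}$ is a correct submodel of $\fA^\kappa_\xi$ containing $x$.
\end{proof}

\section{The notion of forcing}

From now on, assume that $\gch$ holds and $\kappa$ is transfinitely indescribable.

A \emph{node} is a pair $t=(\alpha,i)\in\kappa\times\omega_1$, and its height is $\height(t):=\alpha$. Write $s_\alpha:=(\alpha,0)$. A \emph{tree on $\theta$} is a tree order $\lhd$ on $\theta\times\omega_1$ whose $\alpha^{\text{th}}$ level is $\{\alpha\}\times\omega_1$. A \emph{statement} is an expression of the form $s\lhd t$ or $s\nlhd t$.

The forcing has $\kappa^+$ many coordinates. Coordinate $\eta$ deals with a tree on $\kappa$, and adds a cofinal set of heights, which we call active. Bans will ensure that every chain contains $s_\delta$ for only countably many active $\delta$. Negative information, promising that certain heights will not be active, makes the active heights sparse. Links identify initial parts of the generic object with tapes, which are written by the collapse.

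\subsection*{Regions and atoms}
For each nonzero $\eta<\kappa^+$, fix a surjection $e_\eta:\kappa\to\eta$. Write $\eta[\alpha]:=e_\eta[\alpha]$ and $0[\alpha]:=\emptyset$.

A \emph{region} of height $\theta$ is a pair $R=(\theta,a)$ such that:
\begin{itemize}
\item $\theta\le\kappa$ is either inaccessible or the limit of an increasing $\omega$-sequence of inaccessibles;
\item $a\s\kappa^+$, and $a\cap\eta=\eta[\theta]$ for every $\eta\in a$;
\item $|a|\le\theta$, unless $R=(\kappa,\kappa^+)$.
\end{itemize}
If $a\ne\emptyset$, then $0\in a$. If $(\theta,a)$ and $(\theta',a')$ are regions with $\theta\le\theta'$, then $a\cap a'$ is an initial segment of $a$. So their \emph{intersection} $(\theta,a\cap a')$ is a region.

Conditions will be sets of formal symbols, called \emph{atoms}. There are four kinds of atoms with \emph{coordinate} $\eta$:
\begin{itemize}
\item $\ain(\eta,\alpha)$ and the \emph{negative} atom $\aout(\eta,\alpha)$, both of height $\alpha$;
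\item $\ban(\eta,t,\beta)$, of height $\height(t)$, where $t$ is a node and $\beta<\height(t)$;
\item $\alink(\eta,\gamma,B)$, of height $\gamma$, where $B$ is a template at $\gamma$.
\end{itemize}
There are also two kinds of \emph{ground atoms}, which have no coordinate:
\begin{itemize}
\item $\acol(\alpha,i,\beta)$, of height $\alpha$, where $i<\omega_1$ and $\beta<\alpha$;
\item $\tape(\gamma,B,x)$, of height $\gamma$, where $B$ is a template at $\gamma$ and $x\in\bigcup B$ is not a ground atom.
\end{itemize}
All heights are below $\kappa$. An atom \emph{lies in} $(\theta,a)$ if its height is below $\theta$ and its coordinate, if any, is in $a$. For a set of atoms $p$, let $p\res R$ consist of its atoms that lie in $R$. For an ordinal $\nu$, obtain $p\res\nu$ by deleting the atoms with coordinates $\ge\nu$.

Templates and the posets $\CC_\theta$ are defined along with the atoms, by recursion on height. Let $\gamma$ be the limit of an increasing $\omega$-sequence of inaccessibles. A \emph{template at $\gamma$} is a family $B$ of sets of atoms, with heights below $\gamma$ and coordinates below $\gamma^+$, such that:
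\begin{itemize}
\item $B$ is closed under unions of increasing $\omega$-sequences and under all maps $x\mapsto x\res\nu$;
\item $\{x\res0\mid x\in B\}=\CC_\gamma$;
\item if $x,y\in B$ and $x\res\nu\s y=y\res\nu$, then some $x'\in B$ satisfies $x\s x'$ and $x'\res\nu=y$.
\end{itemize}
For a set $c$ of ground atoms, the content of the \emph{tape} $(\gamma,B)$ is
$$c(\gamma,B):=(c\res(\gamma,\emptyset))\cup\{x\mid\tape(\gamma,B,x)\in c\}.$$
Let $\CC_\theta$ consist of all sets $c$ of ground atoms of height below $\theta$ such that the $\acol$-atoms of $c$ form a condition in $\col(\omega_1,{<}\theta)$, only countably many tapes occur in $c$, and $c(\gamma,B)\in B$ for each of them. For an inaccessible $\delta$, an atom of height below $\delta$ is, apart from its coordinate, an element of $V_\delta$.

\subsection*{The conditions}
We define a poset $\PP(R)$ for every region $R$, and write $\PP_\eta:=\PP(\kappa,\eta)$. Once $\PP_\eta$ has been defined, we pick a $\PP_\eta$-name $\dot T_\eta$ for a tree on $\kappa$, and a condition $Y_\eta\in\PP_\eta$ that consists of negative atoms. The choice will be made in the proof of Theorem~\ref{final}.

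A set of atoms is \emph{$\eta$-bounded below $\delta$} if, for some $\alpha<\delta$, its heights are below $\alpha$ and its coordinates are in $\eta[\alpha]$. Let $W_\eta$ consist of all pairs $(u,\varphi)$ such that $u$ is $\eta$-bounded below $\kappa$, $\varphi$ is a statement, and every condition in $\PP_\eta$ that includes $u\cup Y_\eta$ forces $\varphi$ to hold in $\dot T_\eta$. A set of atoms \emph{certifies $\varphi$ below $\delta$}, at coordinate $\eta$, if it includes some $u$ which is $\eta$-bounded below $\delta$ and satisfies $(u,\varphi)\in W_\eta$. If a statement follows, in all trees on $\kappa$, from finitely many statements certified below $\delta$, then it too is certified below $\delta$.

\begin{defn}\label{sound}
Let $S_\eta$ be the set of all inaccessible $\theta\le\kappa$ such that $R:=(\theta,\eta[\theta])$ is a region, and $Y_\eta\res R$ is a condition in $\PP(R)$ which forces the following: the statements about nodes of height less than $\theta$ that are certified below $\theta$ by members of the generic filter are exactly the true statements of some tree on $\theta$ with no cofinal branch.
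\end{defn}

Let $p$ be a set of atoms lying in a region of height $\theta$. We say that $\alpha$ is \emph{active at $\eta$} if $\ain(\eta,\alpha)\in p$, and that $\alpha$ is \emph{linked at $\eta$} if $p$ contains some $\alink(\eta,\alpha,B)$. With $\eta$ understood, let $t^+$ be the least height above $\height(t)$ that is active at $\eta$, or $\theta$ if there is none. We say that $p$ \emph{settles} $s\lhd t$, or $s\nlhd t$, if it certifies this statement below $t^+$. A \emph{shadow} of $\ban(\eta,t,\beta)$ in $p$ is an atom $\ban(\eta,t',\beta)\in p$ of smaller height such that $p$ settles $t'\lhd t$.

We say that $p$ \emph{obeys} $\ban(\eta,t,\beta)$ \emph{at $\alpha$} if:
\begin{itemize}
\item whenever $\beta<\alpha<\height(t)$ and $\alpha$ is active at $\eta$, $p$ settles $s_\alpha\nlhd t$;
\item whenever $\beta<\alpha\le\height(t)$ and $\alpha$ is linked at $\eta$, the ban has shadows in $p$ at cofinally many heights below $\alpha$.
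\end{itemize}
It \emph{obeys} the ban if it does so at every $\alpha$.

A region $(\gamma,b)$ is \emph{active} in $p$ if $\gamma$ is active at every $\eta\in b$, and \emph{linked} in $p$ if $\gamma$ is linked at every $\eta\in b$. Let $\pi_b$ be the map on atoms that replaces each coordinate $\eta\in b$ by $\otp(b\cap\eta)$ and fixes the ground atoms.

\begin{defn}\label{poset}
For $R=(\theta,a)$, let $\PP(R)$ consist of all sets $p$ of atoms lying in $R$ such that:
\begin{itemize}
\item[(P1)] $c:=p\res0$ is in $\CC_\theta$.
\item[(P2)] $p$ has countably many bans, and at most $|\alpha|+\aleph_0$ negative atoms of each height $\alpha$. Countably many active regions account for all its $\ain$-atoms, and countably many linked regions account for all its $\alink$-atoms. Here $(\gamma,b)$ accounts for those of height $\gamma$ with coordinate in $b$. All $\alink$-atoms of the same height have the same template.
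\item[(P3)] If $\delta$ is active at $\eta$, then $\delta\in S_\eta$ and $\aout(\eta,\delta)\notin p$. If $\delta$ is active at $\eta$, or if $\delta=\theta$ is inaccessible and $\eta\in a$, then $\{\alpha<\delta\mid\aout(\eta,\alpha)\in p\}\in I^\delta_{\otp(\eta[\delta])}$.
\item[(P4)] Suppose that $(\gamma,b)$ is linked, with template $B$, and put $\nu:=\otp(b)$. Then for each $\eta\in b$, cofinally many heights below $\gamma$ are active at $\eta$. Moreover, $\pi_b$ carries $\PP(\gamma,b)$ onto $\{x\res\nu\mid x\in B\}$, and $p\res(\gamma,b)$ is equal to
$$c[\gamma,b]:=\pi_b^{-1}[c(\gamma,B)\res\nu].$$
\item[(P5)] If $\delta$ is active at $\eta$, then $p$ contains every atom of $Y_\eta\res R$ that does not lie in $(\delta,\eta[\delta])$. If $p$ has a ban with coordinate $\eta$, then $Y_\eta\res R\s p$.
\item[(P6)] $p$ obeys all of its bans.
\end{itemize}
\end{defn}

A \emph{site} of $p\in\PP(\theta,a)$ is a region $(\theta',a')$, with $\theta'\le\theta$ and $a'\s a$, that is active in $p$, linked in $p$, or of height $\theta$. In the last two cases, which include the case $a'=\emptyset$, the site is \emph{free}. We call $p$ \emph{anchored} if for every $\eta\in a$, either $\theta\in S_\eta$ or cofinally many heights below $\theta$ are active at $\eta$.

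\begin{remarks} We shall use the following throughout.
\begin{itemize}
\item[i.] (\emph{Transitivity}) If $p$ obeys a shadow of a ban at some $\alpha$ below the height of the shadow, then it obeys the ban itself at $\alpha$.
\item[ii.] (\emph{Stabilization}) Along an increasing sequence of sets of atoms, $t^+$ can only decrease, and so it is eventually constant. Whatever is settled about $t$ at a stage beyond that point is settled by the union.
\item[iii.] If $R'$ is a site of $p$, then $p\res R'\in\PP(R')$, and $p\res R'$ is anchored if $p$ is. The point is that $t^+$ is unchanged for the bans lying in $R'$. If $a'$ is an initial segment of $a$, then $\PP(\theta,a')\s\PP(\theta,a)$.
\item[iv.] $\PP(R)$ is closed under unions of increasing $\omega$-sequences, and it suffices to verify (P4) for the countably many regions of (P2). These two assertions are proved together by induction on height. For the first, use stabilization. For the second, note that any linked region is a countable increasing union of initial segments of the given ones, and that both $\PP(\gamma,b)$ and $B$ are closed under restrictions and under such unions.
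\item[v.] Suppose that $(\delta,d)$ is a region and $\delta\le\gamma$. If $\gamma$ is linked at $\eta\in d$ in a condition $p$, then it is linked at all members of $\eta[\gamma]\supseteq d\cap\eta$. So all such $\eta$ belong to a single linked region, namely the one given by the union of the sets $\eta[\gamma]\cup\{\eta\}$.
\end{itemize}
\end{remarks}

\begin{lemma}\label{cc}
If $\theta$ is inaccessible, then $\PP(\theta,a)$ has the $\theta^+$-cc.
\end{lemma}
\begin{proof}
Let $\langle p_i\mid i<\theta^+\rangle$ be given. We may assume that one $\alpha<\theta$ exceeds the heights of all their non-negative atoms. Let $b_i$ be the set of coordinates of the atoms of $p_i$ of height below $\alpha$, so that $|b_i|<\theta$. We may assume that the $b_i$ form a $\Delta$-system, and that the $p_i$ agree on the atoms of height below $\alpha$ that are ground or have coordinate in the root. Then $p_i\cup p_j$ agrees with $p_i$ on $b_i$ below height $\alpha$, and likewise for $j$. It follows that $p_i\cup p_j$ is a condition. Note that templates of a common height agree, since they both occur at coordinate $0$.
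\end{proof}

\begin{lemma}\label{amalg}
Suppose that $p\in\PP(R)$, that $R'=(\theta',a')$ is a site of $p$, and that $y\in\PP(R')$ extends $p\res R'$. If $R'$ is not free, suppose also that $p\cup y$ obeys all bans of $p$ outside $R'$. Then there is $p'\in\PP(R)$ with $p\cup y\s p'$ and $p'\res R'=y$.

Moreover, suppose that $d\supseteq a'$, and that for every $\gamma\ge\theta'$, the members of $d$ at which $\gamma$ is linked in $p$ belong to a single linked region of height $\gamma$. Then we may arrange that every atom of $p'\setminus(p\cup y)$ with coordinate in $d$ lies in a linked site of $p$ of height less than $\theta'$.
\end{lemma}
\begin{proof}
By Remark~v, $d:=a'$ always qualifies. Write $R=(\theta,a)$, and fix a countable family $\mathcal L$ of linked regions as in (P2).

\begin{claim}\label{glue}
Suppose that $\{(R_j,y_j)\mid j\in J\}$ is a countable family containing $(R',y)$, in which all the other $R_j$ are free sites of $p$. Suppose that $p\res R_j\s y_j\in\PP(R_j)$, and that any two of the $y_j$ agree on the intersection of their regions. Suppose that the family contains a pair $((\theta,\emptyset),c')$, as well as $((\gamma,b),c'[\gamma,b])$ for all $(\gamma,b)\in\mathcal L$. Then $q:=p\cup\bigcup_jy_j$ is in $\PP(R)$.
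\end{claim}
\begin{proof}
We have $q\res R_j=y_j$ for all $j$. This yields (P1), (P2), (P4) and the first part of (P3). Write $R_j=(\theta_j,a_j)$.

Consider $\delta$ and $\eta$ as in the second part of (P3). If $\eta\in a_j$ and $\delta\le\theta_j$ for some $j$, then $y_j$ takes care of them. Otherwise, we have added only countably many bounded subsets of $\delta$.

For (P5), suppose that $\delta$ is active at $\eta$ in $y_j$. If $\theta_j=\theta$, then $Y_\eta\res R$ lies in $R_j$. Otherwise, some $\delta'\in(\delta,\theta_j]$ is active at $\eta$ in $p$, so $p$ contains the part of $Y_\eta\res R$ outside $R_j$. Bans are treated in the same way.

For (P6), a ban lying in some $R_j$ is obeyed thanks to $y_j$. Any other ban $\ban(\eta,t,\beta)$ is in $p$, and its $t^+$ is unchanged. Suppose that $\alpha>\beta$ is active or linked at $\eta$ in $y_j$, so that $\theta_j\le\height(t)$. If $R_j$ is not free, then the hypothesis of the lemma applies. Otherwise, $\theta_j$ is linked at $\eta$. Then the ban has a shadow in $p$ of height in $(\alpha,\theta_j)$, which $y_j$ obeys, and we use transitivity.
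\end{proof}

We now define $c'$. Below $\theta'$, it is the ground part of $y$. From $\theta'$ on, it has the $\acol$-atoms of $p$, and we extend the tapes $(\gamma,B)$ that occur in $p$ by recursion on $\gamma$.

If the tape is used by a link of $p$, let $(\gamma,b^*)$ be a linked region containing all members of $d$ at which $\gamma$ is linked. Otherwise, let $b^*:=\emptyset$. Let $y^*$ be the restriction to $(\gamma,b^*)$ of
$$p\cup y\cup(c'\res(\gamma,\emptyset))\cup\bigcup\{c'[\bar\gamma,b]\mid(\bar\gamma,b)\in\mathcal L,\ \bar\gamma<\gamma\}.$$
By Claim~\ref{glue}, applied to $p\res(\gamma,b^*)$ and the restricted pieces, $y^*\in\PP(\gamma,b^*)$. As $B$ is a template, we may extend the content of the tape so that $c'[\gamma,b^*]=y^*$.

We must check that the pieces continue to agree. Let $(\gamma,b)\in\mathcal L$. Then $c'[\gamma,b]$ is a condition extending $p\res(\gamma,b)$.

$\br$ It agrees with the pieces of the same height, since they are read from the same tape, and the two sets of coordinates meet in a common initial segment.

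$\br$ It agrees with a piece $c'[\bar\gamma,\bar b]$ of smaller height, by (P4) for $c'[\gamma,b]$ and the linked region $(\bar\gamma,\bar b\cap b)$.

$\br$ It agrees with $y$. For $\gamma<\theta'$, this is (P4) for $y$. For $\gamma\ge\theta'$, it follows from $a'\cap b\s b^*$.

So Claim~\ref{glue} produces $p'$. If $(\gamma,b)\in\mathcal L$ and $\gamma\ge\theta'$, then the atoms of $c'[\gamma,b]$ with coordinate in $d$ belong to the corresponding $y^*$. The moreover part follows by induction on $\gamma$.
\end{proof}

In particular, $\PP_\eta$ is a complete suborder of $\PP_\xi$ whenever $\eta\le\xi\le\kappa^+$.

Extending a condition at the coordinates below $\eta$ may extend its tapes, and thereby affect higher coordinates. The next lemma limits this effect. Suppose that $\delta$ is active at $\eta$ in $p\in\PP(\theta,a)$. The \emph{$(\delta,\eta)$-cut} of $p$ is the free site $(\gamma,\eta[\gamma])$, where $\gamma$ is the least height above $\delta$ that is linked at $\eta$, or $\theta$ if there is none.

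\begin{lemma}\label{cut}
Suppose that $Q$ is the $(\delta,\eta)$-cut of $p\in\PP(R)$, that $y\in\PP(Q)$ extends $p\res Q$, and that $(\delta,d)$ is a region with $\eta\in d$. Let $k$ be either $\emptyset$ or $\{\ban(\eta,t',\beta)\}$. In the latter case, suppose that $Y_\eta\res R\s p$, that $p\cup y$ obeys this ban, that $\height(t')<\delta$, and that no height in $[\height(t'),\delta)$ is active or linked at $\eta$ in $p$.

Then there is $p'\in\PP(R)$ including $p\cup y\cup k$ such that:
\begin{enumerate}
\item $p'\res(\delta,\eta[\delta])=y\res(\delta,\eta[\delta])$;
\item every atom of $p'\setminus(p\cup y\cup k)$ with coordinate in $d$ lies in a linked site of $p$ of height less than $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Q=(\gamma,\eta[\gamma])$. We apply Lemma~\ref{amalg} to $Q$ and the set $d\cup\eta[\gamma]$. This set qualifies by Remark~v. Indeed, $d\cap\eta\s\eta[\gamma]$, and a region of height at least $\gamma$ that contains a member of $d\setminus\eta$ includes $\eta[\gamma]$. Let $q$ be the outcome. A height in $(\delta,\gamma)$ is not linked at any member of $d\setminus\eta$, and $q\res Q=y$. So $q$ satisfies (1) and (2).

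Suppose that $k\neq\emptyset$. Any new height that is active or linked at $\eta$ in $q$ is below an old linked one, which is below $\height(t')$. So, by transitivity, $q$ obeys the ban. Hence, for $R':=(\delta,\eta[\delta]\cup\{\eta\})$, the set $(q\res R')\cup k$ is in $\PP(R')$. Apply Lemma~\ref{amalg} to it and to $d$. The tapes below $\delta$ do not change, so no further atom with coordinate in $d$ is added.
\end{proof}

From now on, the first model of any filtration is assumed to contain the sequence of all the objects $e_\eta,Y_\eta,W_\eta,S_\eta$ defined so far. For a region $R=(\theta,a)$ and a $\theta$-filtration $\vec M$, let
$$\Delta(R,\vec M):=\{\aout(\eta,\beta)\mid\exists\alpha\in C(\vec M)\cap(\beta+1)\ \exists r\in\PP(R)\cap M_\alpha\ [\aout(\eta,\beta)\in r]\}.$$
By the normality of the ideals, this is a condition in $\PP(R)$.

\begin{lemma}\label{reflect}
Suppose that $\vec M$ is a $\theta$-filtration and that $R=(\theta,a)\in M_\theta$ is a region with $|a|\le\theta$. Then for $I^\theta_{\otp(a)}$-almost all $\delta$, we have that $\delta\in C(\vec M)$ is inaccessible, $\bar R:=(\delta,a\cap M_\delta)$ is a region, and:
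\begin{enumerate}
\item for $r\in\PP(R)\cap M_\delta$, $r\res\bar R$ is in $\PP(\bar R)$, and the rest of $r$ consists of negative atoms of height at least $\delta$;
\item for every dense $D\s\PP(R)$ in $M_\delta$, the set $\{r\res\bar R\mid r\in D\cap M_\delta\}$ is predense in $\PP(\bar R)$;
\item if $\eta\in M_\delta$, $a=\eta[\theta]$ and $\theta\in S_\eta$, then $\delta\in S_\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\nu:=\otp(a)$. Apart from ideals, the definition of $\PP(R)$ uses only the following data, for $\eta\in a$: $e_\eta\res\theta$, $S_\eta\cap\theta$, $Y_\eta\res R$, and the part of $W_\eta$ that is bounded below $\theta$. After applying $\pi_a$, these data form an element of $H_{\theta^+}$. The ideals on $\theta$ that are used are the $I^\theta_\mu$ for $\mu<\nu$. So the $\pi_a$-copy of $\PP(R)$ is definable in $\fA^\theta_\nu$ from the data, by a formula that does not depend on $R$.

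Take $\delta$ as in Lemma~\ref{filtration}, with $R\in M_\delta$. An atom lying in $R$ belongs to $M_\delta$ iff it lies in $\bar R$. So the collapse of $M_\delta$ sends the data of $R$ to the data of $\bar R$, and the copy of $r$ to the copy of $r\res\bar R$. Correctness now yields the first part of (1). The second part holds because $r$ has fewer than $\theta$ non-negative atoms, and fewer than $\theta$ atoms of each height.

For (2), apply correctness to a maximal antichain in $M_\delta$ that is included in $D$. By Lemma~\ref{cc}, its copy is in $H_{\theta^+}$. By the same lemma, names for subsets of $\theta\times\omega_1$ may be taken in $H_{\theta^+}$. So Definition~\ref{sound} is first-order over $\fA^\theta_\nu$, with the restrictions of $e_\eta$, $Y_\eta$ and $W_\eta$ as extra parameters. This gives (3).
\end{proof}

\section{Main Results}

Let $R'$ be a site of $x\in\PP(R)$. A condition $w\in\PP(R')$ is \emph{compatible} with $x$ if some condition in $\PP(R)$ includes $x\cup w$. A \emph{reduction} of $x$ is an extension of $x\res R'$ in $\PP(R')$ all of whose extensions are compatible with $x$. If every extension of $x$ has a reduction, then for every generic filter containing $x$, the restrictions to $R'$ of its members below $x$ generate a generic filter for $\PP(R')$.

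\begin{thm}\label{reduction}
Suppose that $x\in\PP(R)$ is anchored, and that $(\delta,b)$ is a site of $x$ with $\delta$ inaccessible. Then $x$ has a reduction in $\PP(\delta,b)$.
\end{thm}
\begin{proof}
We use induction on $\rho:=\sup\{\eta+1\mid\eta\in b\}$. Free sites are handled by Lemma~\ref{amalg}, so assume that $(\delta,b)$ is active and $b\neq\emptyset$. For $\zeta\in b\cup\{\rho\}$, write $R_\zeta:=(\delta,b\cap\zeta)$. Note that $R_\eta=(\delta,\eta[\delta])$ for $\eta\in b$. The induction hypothesis and Definition~\ref{sound} give:
\begin{itemize}
\item[$(\star)$] Let $\eta\in b$ and $Q=(\gamma,\eta[\gamma])$. Suppose that $r\in\PP(Q)$ is anchored and includes $Y_\eta\res Q$, that $\delta^*\in S_\eta$, and that $(\delta^*,\eta[\delta^*])$ is a site of $r$. Then $r$ forces that the statements about $\delta^*\times\omega_1$ certified below $\delta^*$ by members of the generic filter are exactly those of a tree on $\delta^*$.
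\end{itemize}

Let $z$ be an anchored condition in which $R_\zeta$ is an active site. Call $\ban(\eta,t,\beta)\in z$ \emph{high} if $\eta\in b\cap\zeta$ and $\beta<\delta\le\height(t)$. By Lemma~\ref{amalg}, high bans are the only obstacle to compatibility.

Given a high ban, let $Q=(\gamma,\eta[\gamma])$ be the $(\delta,\eta)$-cut of $z$. If $\height(t)\ge\gamma$, then the ban has a shadow of height in $[\delta,\gamma)$, and in Claims~\ref{shadow} and~\ref{step} it will suffice to treat this shadow. So we may assume there that $\height(t)<\gamma$. As $z$ is anchored, $t^+\in S_\eta$, and $(\star)$ applies to $z\res Q$ both with $\delta^*=t^+$ and with $\delta^*=\delta$.

\begin{claim}\label{shadow}
Let $z\in\PP(R)$ extend $x$, let $\ban(\eta,t,\beta)$ be a high ban of $z$, and let $\epsilon<\delta$. Then in some extension of $z$, this ban has a shadow of height in $[\epsilon,\delta)$.
\end{claim}
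\begin{proof}
Increase $\epsilon$ so that it exceeds $\beta$ and all heights below $\delta$ that are active or linked in $z$. By $(\star)$, some $r\in\PP(Q)$ extending $z\res Q$ certifies $t'\lhd t$ below $t^+$, for a node $t'$ of height $\epsilon$. The fact that $z$ obeys the ban below $\delta$ amounts to countably many statements $s_\alpha\nlhd t$ and $t''\lhd t$, all certified by $z\res Q$ below $t^+$. By $(\star)$, we may extend $r$ so that it certifies, below $\delta$, the same statements with $t'$ in place of $t$. Now apply Lemma~\ref{cut} with $d:=b$ and $k:=\{\ban(\eta,t',\beta)\}$.
\end{proof}

Apply Claim~\ref{shadow} $\omega$ many times, treating every high ban infinitely often. By stabilization, after extending $x$ we may fix $\gamma_0<\delta$ of countable cofinality such that:
\begin{itemize}
\item all non-negative atoms of $x\res R_\rho$ have height below $\gamma_0$;
\item every high ban of $x$ has shadows at cofinally many heights below $\gamma_0$.
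\end{itemize}

Fix a $\delta$-filtration $\vec M$ with $x,R,b,\gamma_0\in M_0$, and put $C:=C(\vec M)$. For $\eta\in b$, let $X_\eta\in I^\delta_{\otp(b\cap\eta)}$ be the exceptional set of Lemma~\ref{reflect} for $R_\eta$. Put
$$Z:=\Delta(R_\rho,\vec M)\cup\{\aout(0,\alpha)\mid\alpha\in[\gamma_0,\delta)\setminus C\}\cup\{\aout(\eta,\alpha)\mid\alpha\in C\cap X_\eta,\ \eta\in b\cap M_\alpha\}.$$
All atoms of $Z$ have height at least $\gamma_0$, so $w_0:=(x\res R_\rho)\cup Z$ is in $\PP(R_\rho)$. We shall show that it is a reduction of $x$.

Let $\zeta\in b\cup\{\rho\}$, and let $\alpha\in(\gamma_0,\delta)$ be a successor ordinal or an inaccessible. We call $(z,w)$ a \emph{$\zeta$-pair at $\alpha$} if:
\begin{itemize}
\item[(a)] $z\in M_\alpha$ is an anchored condition in $\PP(R')$, for a region $R'\in M_\alpha$ of height above $\delta$, and $R_\zeta$ is a site of $z$;
\item[(b)] $w\in\PP(R_\zeta)$ includes $(z\cup Z)\res R_\zeta$;
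\item[(c)] $z\cup w$ obeys every high ban of $z$ at all heights below $\alpha$.
\end{itemize}
The region $R'$ is kept fixed when a pair is extended. By transitivity and the choice of $\gamma_0$, $(x,w)$ is a $\rho$-pair at $\gamma_0+1$ for every extension $w$ of $w_0$. So it suffices to prove, by induction on $\zeta$, that the two members of any $\zeta$-pair are compatible. Fix $\zeta$, and assume this for all $\eta\in b\cap\zeta$.

\begin{claim}\label{step}
Suppose that $(z,w)$ is a $\zeta$-pair at $\lambda$, that $\ban(\eta,t,\beta)$ is a high ban of $z$, that $\lambda$ is active at $\eta$ in $w$, and that $\beta,\epsilon<\lambda$. Then $(z,w)$ extends to a $\zeta$-pair $(z',w')$ at $\lambda$ such that $z'\cup w'$ settles $s_\lambda\nlhd t$ and contains a shadow of the ban of height in $[\epsilon,\lambda)$.
\end{claim}
\begin{proof}
Increase $\epsilon$ so that it exceeds $\beta$ and all heights below $\lambda$ that are active or linked in $w$. As $z\in M_\lambda$, we have $\eta,t\in M_\lambda$. So $\lambda\in C\setminus X_\eta$, by the definition of $Z$. Note that $b\cap\eta\cap M_\lambda=\eta[\lambda]$.

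Let $Q$ be the $(\delta,\eta)$-cut of $z$. Put $\bar z:=z\res Q$ and $\bar w:=w\res R_\eta$. Then $(\bar z,\bar w)$ is an $\eta$-pair at $\lambda$, so its members have a common extension in $\PP(Q)$. By the main induction hypothesis, all extensions of $\bar z$ have reductions in $\PP(R_\eta)$. So we may take a $\PP(R_\eta)$-generic filter $H$ that contains $\bar w$ and all of whose members are compatible with $\bar z$. Countable subsets of $H$ are in $V$ and have lower bounds in $H$, so the conditions built below are in $V$.

Since $(\lambda,\eta[\lambda])$ is a site of $\bar w$, $H$ induces a generic filter for $\PP(\lambda,\eta[\lambda])$. By Lemma~\ref{reflect}(1),(2) and $Z\res R_\eta\s\bar w$, it follows that $H$ meets $D\cap M_\lambda$ for every dense $D\s\PP(R_\eta)$ in $M_\lambda$. Put
$$K:=\{r\in\PP(Q)\cap M_\lambda\mid \bar z\s r\text{, and $r$ is compatible with every member of }H\}.$$
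Then $\bar z\in K$, and $r\res R_\eta\in H$ for all $r\in K$. Furthermore:
\begin{itemize}
\item[$(\dagger)$] If $r\in K$, and $D\in M_\lambda$ is dense below $r$, then $r$ has an extension in $D\cap K$.
\end{itemize}
Indeed, densely many $y\in\PP(R_\eta)$ are either incompatible with $r$ or a reduction of an extension of $r$ in $D$. Take such a $y$ in $H\cap M_\lambda$, and use elementarity.

\smallskip
\emph{Splitting.} Say that $y\in\PP(R_\eta)$ \emph{splits} if it is a common reduction of two extensions of $\bar z$ that certify, below $t^+$, the statements $t_0\lhd t$ and $t_1\lhd t$ respectively, for distinct nodes $t_0,t_1$ of the same height in $[\epsilon,\delta)$. We claim that densely many $y$ either split or are incompatible with $\bar z$.

Otherwise, take a generic filter containing a condition with no such extension. It contains $\bar z\res R_\eta$, and hence $Y_\eta\res R_\eta$, so it determines a tree on $\delta$. Let $U$ be the set of nodes $t'$ of height in $[\epsilon,\delta)$ such that the filter contains a reduction of an extension of $\bar z$ certifying $t'\lhd t$ below $t^+$. Then $U$ has at most one node on each level. By $(\star)$, for any two levels in $[\epsilon,\delta)$, densely many extensions of $\bar z$ certify $t'\lhd t$ and $t''\lhd t$ below $t^+$, and $t'\lhd t''$ below $\delta$, for some nodes $t',t''$ on these levels. By genericity, $U$ is a cofinal chain. This contradicts $\delta\in S_\eta$.

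So some member of $H\cap M_\lambda$ splits, and by elementarity the two extensions and the nodes $t_0,t_1$ may be found in $M_\lambda$. Both extensions are then in $K$. Let $\lambda'$ be the next height above $\lambda$ that is active at $\eta$ in $w$, or $\delta$ if there is none. By $(\star)$, some $y_0\in H$ extending $\bar w$ certifies $s\lhd s_\lambda$ below $\lambda'$, for a node $s$ on the level of $t_0$. Choose $t'\in\{t_0,t_1\}\setminus\{s\}$, and $r_0\in K$ certifying $t'\lhd t$ below $t^+$. Then $r_0\cup y_0$ certifies $s_\lambda\nlhd t$ below $t^+$.

By (c), $\bar z\cup\bar w$ certifies, below $t^+$, the countably many statements $s_\alpha\nlhd t$ and $t''\lhd t$ that are needed to obey the ban below $\lambda$. Consider the same statements with $t'$ in place of $t$. By $(\star)$, for each of them, some member of $H$ certifies either it or its negation below $\lambda$. The negation is impossible, by $(\star)$ for $t^+$ and because $r_0\in K$. So we may assume that $y_0$ certifies all of them below $\lambda$.

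\smallskip
\emph{Closing off.} Construct increasing sequences of conditions $r_n\in K$ and $y_n\in H$ such that $y_{n+1}$ includes $r_n\res R_\eta$, and $r_{n+1}$ includes the set $F_n$ of all $\ain$-atoms and $\alink$-atoms of $y_n$ lying in $(\lambda,\eta[\lambda])$. To find $r_{n+1}$, note that $F_n\in M_\lambda$, as it is a subset of $M_\lambda$ of size less than $\lambda$. Apply $(\dagger)$ to the set of conditions that either include $F_n$ or have no extension that does. The second option is excluded by compatibility with $y_n$.

Let $r:=\bigcup_nr_n$, which is in $M_\lambda$. Let $y$ be the restriction of $\bigcup_ny_n$ to the $(\lambda,\eta)$-cut of $w$. This retains everything that was certified below $\lambda'$. Apply Lemma~\ref{cut} twice:
\begin{itemize}
\item to $z$ and $r$, with the region $R_\zeta$ and $k:=\emptyset$, to get $z'$, which we choose in $M_\lambda$;
\item to $w$ and $y$, with the region $(\lambda,b\cap\zeta\cap M_\lambda)$ and $k:=\{\ban(\eta,t',\beta)\}$, to get $w'$.
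\end{itemize}
No new height above $\delta$ is active in $z'$ at a coordinate in $b\cap[\eta,\zeta)$. So $z'\cup w'$ settles $s_\lambda\nlhd t$ and $t'\lhd t$. It remains to verify (b) and (c).

(b) We have $z'\res R_\eta=r\res R_\eta$. The part of this condition lying in $(\lambda,\eta[\lambda])$ is included in $y$, and the rest is included in $Z$. Any other new atom of $z'\res R_\zeta$ lies in a linked site of $z$ of height less than $\delta$. The relevant link is also in $w'$, and $w'$ includes the ground part of $z'$ below $\delta$. So this atom is in $w'$, by (P4).

(c) Consider a high ban of $z'$, with coordinate $\eta'$. Then $\eta'\in M_\lambda$.

$\br$ Suppose that $\eta'<\eta$. Then all $\ain$-atoms and $\alink$-atoms of $w'$ with coordinate $\eta'$ and height below $\lambda$ are in $y$, and hence in $r\s z'$. So (P6) for $z'$ suffices.

$\br$ Suppose that $\eta'\ge\eta$. Then the ban is in $z$, and (c) for $(z,w)$ covers the heights that were active or linked at $\eta'$ in $w$. Any new such height below $\lambda$ is below some $\gamma<\lambda$ that is linked at $\eta'$ in $w$. If the ban concerns this new height, then it has shadows in $z\cup w$ at cofinally many heights below $\gamma$. These are obeyed by $w'$, and we use transitivity.
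\end{proof}

Now let $(z_0,v_0)$ be a $\zeta$-pair at $\alpha_0$. We build an increasing sequence of $\zeta$-pairs $(z_j,v_j)$ at $\alpha_j$, by recursion on $j<\omega_1$.

$\br$ Suppose that no height $\ge\alpha_j$ is active in $v_j$. Then none is linked either. So $z_j\cup v_j$ obeys all high bans, and Lemma~\ref{amalg} provides the desired common extension. In this case, we stop.

$\br$ Otherwise, let $\lambda_j$ be the least such height. Then $(z_j,v_j)$ is a $\zeta$-pair at $\lambda_j$. Apply Claim~\ref{step} $\omega$ many times, with $\epsilon:=\sup_{i<j}\lambda_i$, so that every ban that ever satisfies its hypotheses is treated infinitely often. Let $(z_{j+1},v_{j+1})$ be the pair of unions. As $M_{\lambda_j}$ is closed under $\omega$-sequences, and by stabilization, this is a $\zeta$-pair at $\alpha_{j+1}:=\lambda_j+1$. Each of the treated bans has a shadow in $z_{j+1}\cup v_{j+1}$ of height in $[\epsilon,\lambda_j)$.

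$\br$ At a limit $j$, take unions, and put $\gamma:=\sup_{i<j}\lambda_i$ and $\alpha_j:=\gamma+1$. Then $z_j\in M_{\gamma+1}$, and (c) holds below $\gamma$ by stabilization. Suppose that $\gamma$ is linked at $\eta$ in $v_j$, and that $\ban(\eta,t,\beta)$ is a high ban of $z_j$ with $\beta<\gamma$. Both the link and the ban are present at some stage $i_0<j$. Cofinally many heights below $\gamma$ are active at $\eta$ in $v_{i_0}$, and each of them from $\alpha_{i_0}$ on is one of the $\lambda_i$. So the ban was treated at cofinally many stages. By stabilization, it has shadows at cofinally many heights below $\gamma$, which is (c) at $\gamma$.

Finally, suppose that we never stop. For every limit $j<\omega_1$, the height $\lambda_j$ is already active in $v_i$ for some $i<j$. By Fodor's lemma, some $v_i$ has uncountably many active heights, contradicting (P2).
\end{proof}

Write $\CC:=\CC_\kappa=\PP_0$. This is a $\sigma$-closed poset of size $\kappa$. By Lemma~\ref{amalg}, its $\acol$-atoms collapse every uncountable cardinal below $\kappa$ to $\aleph_1$. It has the $\kappa$-cc. Indeed, given conditions $c_\delta$ for the inaccessible $\delta<\kappa$, Fodor's lemma provides $\delta<\delta'$ such that $c_{\delta'}\res(\delta',\emptyset)\s c_\delta\in\CC_{\delta'}$, and then Lemma~\ref{amalg} applies. Thus $\CC$ forces $\ch$ and $\kappa=\aleph_2=2^{\aleph_1}$.

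\begin{thm}\label{distributive}
Suppose that $\xi<\kappa^+$, and that $\kappa\in S_\eta$ for all $\eta<\xi$. Let $G$ be $\PP_\xi$-generic. Then:
\begin{enumerate}
\item for each $\eta<\xi$, cofinally many $\delta<\kappa$ are active at $\eta$ in members of $G$;
\item every sequence of ordinals in $V[G]$ of length less than $\kappa$ belongs to $V[G\cap\CC]$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $\xi>0$. Let $p\in\PP_\xi$, and let $\dot f$ be a name for a sequence of ordinals of some length $\mu<\kappa$. Fix a $\kappa$-filtration $\vec M$ with $\xi,p,\dot f,\mu\in M_0$, and write $b_\alpha:=\xi\cap M_\alpha$. By Lemma~\ref{reflect}(3), $\kappa\setminus S_\eta\in I^\kappa_\eta\s I^\kappa_\xi$ for all $\eta<\xi$. The ideal $I^\kappa_\xi$ is normal, and it is proper because $\kappa$ is transfinitely indescribable. So there is a cofinal set $A$ of $\delta<\kappa$ that satisfy Lemma~\ref{reflect} for $(\kappa,\xi)$, and such that for all $\eta\in b_\delta$, we have $\delta\in S_\eta$ and $\aout(\eta,\delta)\notin\Delta((\kappa,\xi),\vec M)$.

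For $\delta\in A$ and $q\in\PP_\xi\cap M_\delta$, obtain $q^\delta$ from $q$ by adding $\ain(\eta,\delta)$ for all $\eta\in b_\delta$, together with all negative atoms of height at least $\delta$ that occur in members of $\PP_\xi\cap M_\delta$. Then $q^\delta\in\PP_\xi\cap M_{\delta+1}$. Here (P3) at $\delta$ follows from Lemma~\ref{reflect}(1) and the choice of $A$, (P5) holds since $Y_\eta\in M_\delta$ for $\eta\in b_\delta$, and (P6) holds since the statements that $q$ has to settle are certified below $\delta$, by elementarity. This proves (1).

For (2), take an increasing sequence $\langle\delta_n\mid n<\omega\rangle$ in $A$, with supremum $\gamma$. Let $p_0:=p$, $p_{n+1}:=(p_n)^{\delta_n}$, and $q:=\bigcup_np_n$. Write $b:=b_\gamma$. All non-negative atoms of $q$ lie in $(\gamma,b)$, and $q\res(\gamma,b)\in\PP(\gamma,b)$. Let $B$ be the $\pi_b$-copy of $\PP(\gamma,b)$. By Lemma~\ref{amalg}, $B$ is a template. Obtain $q^*$ from $q$ by adding $\alink(\eta,\gamma,B)$ for all $\eta\in b$, and writing the copy of $q\res(\gamma,b)$ on the tape $(\gamma,B)$. Since all bans of $q$ have height below $\gamma$, $q^*$ is a condition.

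Suppose that $q^*\in G$, and write $\bar R:=(\delta_0,b_{\delta_0})$. For $r\in\PP_\xi\cap M_{\delta_0}$, the part of $r$ outside $\bar R$ is included in $q^*$. So, by (P4),
$$r\in G\iff r\res\bar R\s c[\gamma,b]\text{ for some }c\in G\cap\CC.$$
Hence $G\cap M_{\delta_0}\in V[G\cap\CC]$. All conditions in $\PP_\xi$ are anchored, so by Theorem~\ref{reduction}, $G$ induces a generic filter for $\PP(\bar R)$. By Lemma~\ref{reflect}(2), $G\cap M_{\delta_0}$ then meets every dense set in $M_{\delta_0}$. In particular, it decides all values of $\dot f$.
\end{proof}

We can now prove Theorem~A.

\begin{thm}\label{final}
For a suitable choice of $\langle(\dot T_\eta,Y_\eta)\mid\eta<\kappa^+\rangle$, the poset $\PP:=\PP_{\kappa^+}$ is $\sigma$-closed, has the $\kappa^+$-cc and size $\kappa^+$, and forces that $\kappa=\aleph_2$, that $\gch$ holds, and that there are no $\aleph_2$-Souslin trees.
\end{thm}
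\begin{proof}
Let $\langle(\sigma_\eta,p_\eta)\mid\eta<\kappa^+\rangle$ list every pair in $H_{\kappa^+}$ cofinally often. We make the choices by recursion, ensuring that $\kappa\in S_\eta$.

At stage $\eta$, we may assume that $\sigma_\eta$ is a $\PP_\eta$-name and $p_\eta\in\PP_\eta$, replacing both by $\emptyset$ otherwise. By Theorem~\ref{distributive}, $\PP_\eta$ forces $\ch$ and $\kappa=\aleph_2$. By Specker's theorem, it forces that there is an $\aleph_2$-Aronszajn tree, and $\aleph_1$ many disjoint copies of that tree form a tree on $\kappa$. So we may let $\dot T_\eta$ name a tree on $\kappa$ with no cofinal branch, which is equal to $\sigma_\eta$ whenever $\sigma_\eta$ is such a tree. Take a $\kappa$-filtration $\vec M$ with $\eta,\dot T_\eta,p_\eta\in M_0$, and let $Y_\eta:=\Delta((\kappa,\eta),\vec M)$. Its atoms are higher than all non-negative atoms of $p_\eta$, so $p_\eta\cup Y_\eta\in\PP_\eta$.

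\begin{claim} $\kappa\in S_\eta$.
\end{claim}
\begin{proof}
Consider a $\PP_\eta$-generic filter containing $Y_\eta$. Every statement certified by one of its members is true in $\dot T_\eta$. Conversely, by Lemma~\ref{cc}, a true statement $\varphi$ is forced by a member $r$ of the filter that belongs to $M_\alpha$ for some $\alpha\in C(\vec M)$. Let $u$ consist of the atoms of $r$ of height below $\alpha$. Then $r\s u\cup Y_\eta$, so $(u,\varphi)\in W_\eta$.
\end{proof}

This completes the recursion. By Remark~iv and Lemma~\ref{cc}, $\PP$ is $\sigma$-closed and has the $\kappa^+$-cc. Conditions have size at most $\kappa$, so $\PP=\bigcup_{\xi<\kappa^+}\PP_\xi$ and $|\PP|=\kappa^+$. Thus every sequence of ordinals of length at most $\kappa$ in the extension is added by some $\PP_\xi$. By Theorem~\ref{distributive}, $\PP$ forces $\ch$ and $\kappa=\aleph_2=2^{\aleph_1}$. Counting nice names gives the rest of $\gch$.

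Suppose that some condition forces that there is an $\aleph_2$-Souslin tree. By taking $\aleph_1$ many disjoint copies, we find $\xi<\kappa^+$, $p\in\PP_\xi$ and a $\PP_\xi$-name $\sigma\in H_{\kappa^+}$ such that $p$ forces in $\PP$ that $\sigma$ is a Souslin tree on $\kappa$. Pick $\eta\ge\xi$ with $(\sigma_\eta,p_\eta)=(\sigma,p)$, and let $G$ be $\PP$-generic with $p\cup Y_\eta\in G$. The tree $T$ named by $\sigma$ has no cofinal branch in $V[G\cap\PP_\eta]$, so it is also the tree named by $\dot T_\eta$.

\begin{claim}
For every node $t$ whose height has uncountable cofinality, some $\ban(\eta,t,\beta)$ belongs to a member of $G$.
\end{claim}
\begin{proof}
Let $q\in\PP$ extend $Y_\eta$. Choose $\beta<\height(t)$ above all heights less than $\height(t)$ that are active or linked in $q$. Then $q$ obeys $\ban(\eta,t,\beta)$ vacuously. If no height above $\height(t)$ is linked at $\eta$, then we simply add this ban to $q$. Otherwise, let $\gamma$ be the least such height, add the ban to $q\res(\gamma,\eta[\gamma]\cup\{\eta\})$, and apply Lemma~\ref{amalg}.
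\end{proof}

Work in $V[G]$. By Theorem~\ref{distributive}(1), the set $A:=\{s_\delta\mid\ain(\eta,\delta)\in\bigcup G\}$ has size $\aleph_2$. By the last claim and (P6), whenever $\cf(\height(t))=\omega_1$, the heights of the members of $A$ below $t$ are bounded in $\height(t)$. It follows that every node has only countably many predecessors in $A$. Partitioning $A$ according to the order-type of this set of predecessors, we get $\aleph_1$ many antichains. One of them has size $\aleph_2$, so $T$ is not Souslin. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If (1) holds, then (2) holds in $L$, by Theorem~\ref{lower}. If (2) holds, then it holds in $L$ by Proposition~\ref{basic}, and (1) holds in a forcing extension of $L$, by Theorem~\ref{final}.
\end{proof}

\end{document}
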